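\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}

\title[Time-periodic three-body scattering]
{Asymptotic completeness for three particles with time-periodic short-range
potentials and applications to the AC Stark effect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove asymptotic completeness for three quantum particles in $\R^d$, $d\geq1$,
whose pair potentials are smooth, periodic in time and of order $|y|^{-\mu}$ with
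an arbitrary $\mu>1$. Nothing is assumed about their size, or about the eigenvalues
and resonances of the subsystems. The main point is that the particles cannot
accelerate indefinitely. We show that the cut-off Floquet resolvent of a pair is
polynomially bounded outside a very thin set of quasi-energies, and that for almost
every total quasi-energy two successive fast collisions cannot both take place in
these sets.
\end{abstract}
\maketitle

\section{Introduction}

We study the initial value problem
\begin{equation}\label{eq}
i\partial_tu=H(t)u,\quad u(0)=\psi\in L^2(X),\qquad
H(t)=\tfrac12p^2+\sum_aV_a(t,x^a),
\end{equation}
for three particles of masses $m_1,m_2,m_3>0$ in $\R^d$, $d\geq1$. Here
$X=\{(y_1,y_2,y_3):\sum m_jy_j=0\}$ carries the norm $(\sum m_j|y_j|^2)^{1/2}$,
$p=-i\nabla$, and $a$ runs over the three pairs. We write $X=Y\otimes\R^d$, where
$Y$ is a Euclidean plane. For $a=\{i,j\}$ we choose an orthonormal basis
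$(e_a,n_a)$ of $Y$ such that $X_a=e_a\otimes\R^d$ is the subspace $\{y_i=y_j\}$,
and we put $x=e_a\otimes x_a+n_a\otimes x^a$. For $a\neq b$ we have
$0<|e_a\cdot e_b|<1$. The potentials are subject to the following conditions:
\begin{equation}\label{hyp}
\begin{array}{l}
(i)\ V_a\in\mathcal C^\infty(\R\times\R^d)\text{ is real valued},\\
(ii)\ V_a(t+2\pi,y)=V_a(t,y),\\
(iii)\ \text{for some }\mu>1\text{ and all }m,\beta,\quad
|\partial_t^m\partial_y^\beta V_a(t,y)|\leq C_{m,\beta}\la y\ra^{-\mu-|\beta|}.
\end{array}
\end{equation}
Any other period is reduced to $2\pi$ by scaling.

Let $U(t,t')$, $U_a(t,t')$ and $U_0(t,t')$ be the propagators of $H(t)$,
$\frac12p^2+V_a$ and $\frac12p^2$. We omit the second argument when it is $0$. We
have $U_a(t)=U^a(t)\otimes e^{-itp_a^2/2}$, where $U^a$ is the two-body propagator
in the variable $x^a$. Let $\mathcal H_{pp}$ be the closed span of the eigenvectors
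of the monodromy operator $U(2\pi)$, and let $\Pi^a$ be the projection on the
corresponding subspace for $U^a(2\pi)$. The channel wave operators are
\begin{equation}\label{wave}
\Omega_0^\pm=\slim_{t\to\pm\infty}U(t)^*U_0(t),\qquad
\Omega_a^\pm=\slim_{t\to\pm\infty}U(t)^*U_a(t)\Pi^a .
\end{equation}
Our aim is to prove that their ranges fill $\mathcal H_{pp}^\perp$. This property
is called asymptotic completeness.

For time-independent short-range potentials, completeness is due to Enss \cite{En}
for three particles and to Sigal and Soffer \cite{SS} in general; see also Graf
\cite{Gr} and Yafaev \cite{Yaf}. These proofs use conservation of energy to bound
the velocities. For time-periodic potentials the two-body problem was solved by
Yajima \cite{Ya} and by Kitada and Yajima \cite{KY}. With three particles there is
a new danger. One particle may travel back and forth between the other two and draw
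energy from the field at each collision.

Korotyaev \cite{Ko} and Nakamura \cite{Na} obtained partial results for three
particles by Faddeev's method, under stronger decay assumptions. M\o ller and
Skibsted \cite{MS} proved the limiting absorption principle for $N$-body Floquet
Hamiltonians. Adachi \cite{Ad} obtained a Mourre estimate and minimal velocity
estimates for three particles, and he points out that completeness under a general
short-range condition is unsolved even in this case. Recently Skibsted \cite{Sk}
proved that all channel wave operators exist, and he identified the sum of their
ranges with a subspace of states of finite asymptotic energy. He leaves
completeness for $N\geq3$ as an open problem. We solve it for $N=3$.

\begin{Thm}\label{t1}
Assume \eqref{hyp}. Then the limits \eqref{wave} exist and
\[L^2(X)=\mathcal H_{pp}\oplus\Ran\Omega_0^\pm\oplus\bigoplus_a\Ran\Omega_a^\pm .\]
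\end{Thm}

\begin{Thm}\label{t2}
Assume \eqref{hyp}. Then for every $\psi\in L^2(X)$,
\[\lim_{\lambda\to\infty}\ \sup_{t\in\R}\|\one(|p|\geq\lambda)U(t)\psi\|=0 .\]
\end{Thm}

Our argument has points in common with the scheme which Kian \cite{Ki}, building on Vainberg
\cite{Va}, used for the wave equation with a time-periodic metric. There a
non-trapping condition controls the high frequencies. The remaining obstruction to
decay is located in the cut-off resolvent of the monodromy operator, and the
Fourier--Bloch--Gelfand transform carries bounds for this resolvent over to the
solution. In \cite{Ki} the resolvent is assumed to be bounded up to the threshold.
We cannot assume this, since for $\mu<2$ a pair may have infinitely many
eigenvalues accumulating at the threshold. We prove instead a polynomial bound
outside a very thin set of quasi-energies, which we call the window of the pair.

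Section 2 contains the high frequency estimates. In Section 3 we construct the
windows and show that outside them a fast pair hardly scatters. In Section 4 a
localized Fourier--Bloch--Gelfand transform turns the evolution into rules for
classical broken lines, whose geometry is studied in Section 5. In Section 6 we
represent the solution by a random broken line. If this line accelerated
indefinitely, it would become collinear, and two successive pairs would be in their
windows. This forces the total quasi-energy into a null set. Theorems \ref{t1} and
\ref{t2} are deduced in Section 7, and Section 8 gives examples.

\begin{rem}
The existence of the limits \eqref{wave} is due to Skibsted \cite{Sk}; we include a
short proof. We make no claim for four or more particles, nor for singular or
long-range potentials.
\end{rem}

\section{Local decay and estimates at high frequency}

Throughout, $\frac12<s<1$ and $2s\leq\mu$. The value of $s$ is fixed in Section 4.
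We put $w_a=\la x^a\ra^{-s}$ and $\T=\R/\Z$, and $|\theta|_\T$ is the distance from
$\theta$ to $\Z$. We write $U(2\pi)=e^{-2\pi i\Theta}$ and
$U^a(2\pi)=e^{-2\pi i\Theta^a}$. Only $1$-periodic functions of the quasi-energies
$\Theta$, $\Theta^a$ will occur.

\subsection{Known results}
Let $K=-i\partial_t+H(t)$ be the Floquet Hamiltonian on $L^2(\R/2\pi\Z\times X)$.

\begin{Thm}[M\o ller and Skibsted \cite{MS}]\label{tMS}
There is a closed countable set $\Sigma\subset\T$, formed by the thresholds and the
eigenvalues, such that $\la x\ra^{-s}(K-\theta-i\eta)^{-1}\la x\ra^{-s}$ is
uniformly bounded for $\eta\neq0$ and $\theta$ in any compact subset of
$\T\setminus\Sigma$.
\end{Thm}

We also use two-body completeness (\cite{Ya,KY}, see also \cite{Sk}): the operator
$\slim_{t\to\infty}U^a(t)^*e^{-it(p^a)^2/2}$ exists and its range is
$\Ran(1-\Pi^a)$.

Resolvent bounds give local decay in a standard way. Let $w$ be a bounded real
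function of $x$, and suppose that $\|w(K-\theta-i\eta)^{-1}w\|\leq\Gamma$ for
$\theta\in S\subset\T$ and $\eta\neq0$. Then
\begin{equation}\label{kato}
\int_\R\|wU(t)\one_{\overline S}(\Theta)\varphi\|^2dt\leq C\Gamma\|\varphi\|^2
\end{equation}
with an absolute constant $C$. Indeed, the corresponding bound for $e^{-i\tau K}$
is given by \cite[Theorem XIII.30]{RS} and its proof. One applies it to
$\Phi(t)=U(t)\one_{\overline S}(\Theta)\varphi$, $0\leq t<2\pi$, using
$(e^{-i\tau K}\Phi)(t+\tau)=U(t+\tau,t)\Phi(t)$. The same holds for $U^a$.

\subsection{High frequencies}
The constants in this subsection depend on the potentials only through the bounds
in \eqref{hyp}. The next proposition also holds, with the same proof, for a single
pair, that is, for $X=\R^d$ and $X_a=\{0\}$. Its cut-offs are flat near the $X_a$,
like those of \cite{Gr,Yaf}, but they live in momentum space.

\begin{prop}\label{p1}
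Let $O\subset X\setminus\{0\}$ be open, $\chi\in\mathcal C_0^\infty(O)$,
$\chi_a\in\mathcal C_0^\infty(O\setminus X_a)$ and $N\in\mathbb N$. For all large
$\lambda$, all solutions $u$ of \eqref{eq} and all intervals $I\ni t_0$,
\begin{multline}\label{hf}
\sup_I\|\chi(p/\lambda)u\|^2+\lambda\sum_a\int_I\|w_a\chi_a(p/\lambda)u\|^2dt\\
\leq C\|\one_O(p/\lambda)u(t_0)\|^2+C\lambda^{-N}\sum_a\int_I\|w_au\|^2dt .
\end{multline}
\end{prop}

\begin{proof}
Say that $\chi\in\mathcal C_0^\infty(O)$ is adapted to $q\in O$ if for each $a$ the
following holds: if $q^a\neq0$, then $q^a\cdot p^a>0$ on the support of $\chi$; if
$q^a=0$, then $\chi$ does not depend on $p^a$ near $X_a$. At most one $q^a$
vanishes, so there is an adapted function equal to $1$ near $q$. For
$\zeta\in\mathcal C_0^\infty$ the operators $w_a^{\pm1}\zeta(p/\lambda)w_a^{\mp1}$
are uniformly bounded. By a partition of unity it therefore suffices to estimate
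$v=\chi(p/\lambda)u$ for $\chi$ adapted to $q$, and $w_av$ when $q^a\neq0$.

Write $V_b=V_b^\flat+V_b^\sharp$, where $V_b^\flat$ is obtained by a smooth even
cut-off at spatial frequency $\sqrt\lambda$. Then $|V_b^\flat|\leq Cw_b^2$ and
$|V_b^\sharp|\leq C_N\lambda^{-N}w_b^2$. Multiplication by $V_b^\flat$ preserves
$p_b$ and changes $p^b$ by $O(\sqrt\lambda)$. We have
\[i\partial_tv=\Big(\tfrac12p^2+\sum_bV_b^\flat\Big)v+f,\qquad
f=\sum_b\big([\chi(p/\lambda),V_b^\flat]u+\chi(p/\lambda)V_b^\sharp u\big).\]
Choose $\tilde\chi_b\in\mathcal C_0^\infty(O\setminus X_b)$ equal to $1$ near the
support of $\nabla_{p^b}\chi$. Let $G$ be a bounded real function of $x$ with
compactly supported Fourier transform. For large $\lambda$, the number
$\la Gv,[\chi(p/\lambda),V_b^\flat]u\ra$ does not change if $u$ is replaced by
$\tilde\chi_b(p/\lambda)u$ in both factors. Hence
\begin{equation}\label{err}
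|\la Gv,f\ra|\leq C\sum_b\big(\|w_b\tilde\chi_b(p/\lambda)u\|^2
+\lambda^{-N}\|w_bu\|^2\big).
\end{equation}
With $G=1$ this bounds the derivative of $\|v\|^2$.

Now let $q^a\neq0$. Let $h$ be the convolution of $\la\cdot\ra^{-s}$ with a nonzero
nonnegative Schwartz function on $\R$ whose Fourier transform has compact support.
Take $G=\int_{-\infty}^{q^a\cdot x^a}h^2$, and write $h$ for $h(q^a\cdot x^a)$, so
that $h\geq cw_a$. The function $hv$ has its momenta in
$\{q^a\cdot p^a\geq c\lambda\}$. Therefore
\[\tfrac d{dt}\la v,Gv\ra\geq\la hv,(q^a\cdot p^a)hv\ra-2|\la Gv,f\ra|
\geq c\lambda\|w_av\|^2-2|\la Gv,f\ra| .\]
Integrating and using \eqref{err}, we obtain \eqref{hf} with finitely many extra
terms $C\int_I\|w_b\tilde\chi_b(p/\lambda)u\|^2dt$ on the right. Each of them is
$C\lambda^{-1}$ times a term of the type on the left. After $N$ iterations we
conclude by $\|w_b\tilde\chi_b(p/\lambda)u\|\leq C\|w_bu\|$.
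\end{proof}

A quantity depending on a large integer $k$ is \emph{negligible} if it is
$O(k^{-N})$ for all $N$. A vector is \emph{concentrated} in a set of positions $y$,
or of momenta $p$, if its part outside this set has negligible norm. The bound on
momenta in the next lemma is of the kind found by Bourgain \cite{Bo} on the torus.

\begin{lem}\label{l1}
Fix $\kappa,m>0$ and let $1\leq T\leq k^m$. Let $u$ be a solution with $\|u\|\leq1$
such that $u(t_0)$ is concentrated in $|p|\leq k^\kappa$ and in
$|y-x|\leq Tk^{2\kappa}$. Then, for $|t-t_0|\leq T$, $u(t)$ is concentrated in
$|p|\leq2k^\kappa$ and in $|y-x|\leq3Tk^{2\kappa}$.
\end{lem}

\begin{proof}
We may assume that $u(t_0)$ has momenta $|p|\leq k^\kappa$. Apply \eqref{hf} with
$O=\{|p|>1\}$ and $\lambda=2^jk^\kappa$, $j\geq0$. It follows that
$\one(|p|\geq2k^\kappa)u(t)$ is negligible in $H^1$. Put $R=Tk^{2\kappa}$. Let
$f,\tilde f$ be smooth functions of $|y-x|/R$, equal to $0$ on $[0,1]$ and to $1$
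on $[3,\infty)$, with $\tilde f=1$ near the support of $f$. Up to negligible terms,
Duhamel's formula gives
\[\sup\|fu\|\leq CTR^{-1}\sup\|\la p\ra\tilde fu\|
\leq Ck^{-\kappa}\sup\|\tilde fu\|.\]
We iterate this with nested cut-offs.
\end{proof}

\section{The cut-off resolvent of a pair}

In this section we find the quasi-energies at which a pair can scatter at high
speed. Set
\[D=4d+2,\qquad M=22(2D+1)^2 .\]
From now on $\lambda$ runs over $\{2,4,8,\dots\}$ and $\sigma=\lambda^{-M}$.

\subsection{Windows}
Fix a pair $a$. In this subsection the configuration space is $\R^d$, $V=V_a$,
$w=\la y\ra^{-s}$, $K_0=-i\partial_t+\frac12p^2$ and $K=K_0+V$. With a small
constant $c_0>0$ chosen below, the \emph{window} is
\[B^a_\lambda=\big\{\theta\in\T:\ |\theta|_\T<\sigma\ \text{ or }\
\|w\one_{[\theta-\sigma,\theta+\sigma]}(K)\|>c_0|\theta|_\T\big\}.\]
This is well defined because $e^{-it}Ke^{it}=K+1$. Let $\tilde B^a_\lambda$ be the
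closed $\sigma$-neighborhood of $B^a_\lambda$. Both sets shrink as $\lambda$
increases.

\begin{prop}\label{p2}
1) For $\sigma\leq\delta\leq\frac12$, the set
$B^a_\lambda\cap\{|\theta|_\T\geq\delta\}$ is covered by $C\delta^{-D}$ arcs of
length $6\sigma$.

2) For $\theta\notin B^a_\lambda$ and $\eta\neq0$ we have
$\|w(K-\theta-i\eta)^{-1}w\|\leq C\sigma^{-3}$.
\end{prop}

\begin{proof}
1) The trace theorem on spheres gives $\|wf(|p|)\|^2\leq C\int|f(r)|^2dr$ for $f$
supported in $[1,\infty)$. Applying it to each Fourier mode in $t$, we get
$\|w\one(|p|>R)(K_0+i)^{-1}\|\leq CR^{-1/2}$. Thus $w(K_0+i)^{-1}$ differs by
$O(R^{-1/2})$ from $\one(|y|\leq R)w\one(|p|\leq R)(K_0+i)^{-1}$, whose
Hilbert--Schmidt norm is $O(R^d)$. Take $R=C\delta^{-2}$. Then $w\one_{[-1,2]}(K)$
lies within $c_0\delta/2$ of an operator of Hilbert--Schmidt norm
$O(\delta^{-2d})$.

Choose a maximal $3\sigma$-separated family $\theta_j\in[0,1)$ in the set under
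consideration. There are unit vectors
$v_j\in\Ran\one_{[\theta_j-\sigma,\theta_j+\sigma]}(K)$ with $\|wv_j\|>c_0\delta$.
They are orthogonal, so there are at most $C\delta^{-4d-2}$ of them.

2) We use Yokoyama's conjugate operator \cite{Yo}
$\mathcal A=\frac12(y\cdot p\la p\ra^{-2}+\la p\ra^{-2}p\cdot y)$ and G\'erard's
energy method \cite{Ge}, keeping track of the constants. We have
$\mathcal B=i[K,\mathcal A]=p^2\la p\ra^{-2}+i[V,\mathcal A]$. By the symbolic
calculus, $w^{-1}[V,\mathcal A]w^{-1}$ and $[\mathcal B,\mathcal A]$ are bounded.
Put $\delta=|\theta|_\T\geq\sigma$. Considering separately $p^2\geq\delta$ and
$p^2<\delta$, we see that for $n\in\Z$
\[1\leq2\delta^{-1}p^2\la p\ra^{-2}+4\delta^{-2}(n+\tfrac12p^2-\theta)^2 .\]
Hence, for $v$ in the domain of $K$,
\[\|v\|^2\leq2\delta^{-1}\la v,\mathcal Bv\ra
+C_1\delta^{-2}\big(\|(K-\theta)v\|^2+\|wv\|^2\big).\]
Since $\theta\notin B^a_\lambda$, we have
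$\|wv\|\leq c_0\delta\|v\|+\sigma^{-1}\|(K-\theta)v\|$. The choice $4C_1c_0^2=1$
gives
\begin{equation}\label{mourre}
\|v\|^2\leq4\delta^{-1}\la v,\mathcal Bv\ra+C\sigma^{-4}\|(K-\theta)v\|^2 .
\end{equation}

For $S\geq1$ put $g=\la\mathcal A/S\ra^{-s}$ and
$F=\int_0^{\mathcal A/S}\la r\ra^{-2s}dr$. The first two commutators of $K$ with
$\mathcal A/S$ are $O(S^{-1})$ and $O(S^{-2})$. As $s<1$, the Helffer--Sj\"ostrand
commutator expansion (see \cite{Ge}) gives
\[\|[K,g]g^{-1}\|\leq CS^{-1},\qquad
\|g^{-1}(i[K,F]-S^{-1}g\mathcal Bg)g^{-1}\|\leq CS^{-2}.\]
Let $u=(K-\theta-i\eta)^{-1}f$ with $0<|\eta|\leq S^{-1}$. Since
$|\eta|\|u\|^2\leq|\la u,f\ra|$, we have
$|\la u,[K,F]u\ra|\leq C\|gu\|\|g^{-1}f\|$. Now \eqref{mourre} with $v=gu$ yields
\[\|gu\|^2\leq C\sigma^{-1}\big(S\|gu\|\|g^{-1}f\|+S^{-1}\|gu\|^2\big)
+C\sigma^{-4}\big(\|f\|^2+S^{-2}\|gu\|^2\big).\]
Taking for $S$ a large multiple of $\sigma^{-2}$, we obtain
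$\|gu\|\leq C\sigma^{-3}\|g^{-1}f\|$. This proves the claim for
$|\eta|\leq S^{-1}$, because $\|g^{-1}w\|\leq\|\la\mathcal A\ra^sw\|<\infty$. For
$|\eta|>S^{-1}$ it is trivial.
\end{proof}

Let $E^a_\lambda$ be the spectral projection of $\Theta^a$ on the closure of
$\T\setminus B^a_\lambda$. By \eqref{kato},
\begin{equation}\label{ld}
\int_\R\|wU^a(t)E^a_\lambda\varphi\|^2dt\leq C\lambda^{3M}\|\varphi\|^2 .
\end{equation}
The polynomial loss is harmless in \eqref{hf}. This shows that a fast pair outside
its window is almost free, over time intervals of any length.

\begin{prop}\label{p3}
For all $t_0,t\in\R$ we have
\[\big\|\one(|p|\geq\lambda/2)\big(U^a(t,t_0)-e^{-i(t-t_0)p^2/2}\big)
U^a(t_0)E^a_\lambda\big\|\leq C\lambda^{-1}.\]
\end{prop}

\begin{proof}
We may assume that $\lambda$ is large. Let $u(t)=U^a(t)E^a_\lambda\varphi$ with
$\|\varphi\|=1$, and let $u_0$ be a normalized free solution. Let
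$\lambda'\geq\lambda$, and let
$\chi,\tilde\chi\in\mathcal C_0^\infty(\R^d\setminus\{0\})$ be real, with
$\tilde\chi=1$ near the support of $\chi$. By Proposition \ref{p1} and \eqref{ld},
$\int\|w\tilde\chi(p/\lambda')u\|^2dt\leq C/\lambda'$. The trace theorem gives the
same bound for $w\chi(p/\lambda')u_0$. Splitting $V=V^\flat+V^\sharp$ at frequency
$\sqrt{\lambda'}$, we find
\[\int_\R|\la\chi(p/\lambda')u_0,Vu\ra|\,dt
\leq C/\lambda'+C_N\lambda'^{-N}\lambda^{3M/2}\leq C/\lambda'.\]
We conclude by Duhamel's formula and a dyadic sum over $\lambda'$.
\end{proof}

\subsection{Two windows are rarely compatible}
Let $\mathcal E_\lambda$ be the set of $\theta\in\T$ for which there are pairs
$a\neq b$ and $q\in Y$, $|q|\leq\lambda^2$, such that, modulo $1$,
\[\big|\theta-\tfrac12|q|^2\big|_\T\leq\sigma,\quad
\operatorname{dist}\big(\tfrac12(n_a\cdot q)^2,\tilde B^a_\lambda\big)\leq\sigma,\quad
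\operatorname{dist}\big(\tfrac12(n_b\cdot q)^2,\tilde B^b_\lambda\big)\leq\sigma.\]

\begin{prop}\label{p4}
Almost every $\theta\in\T$ belongs to only finitely many $\mathcal E_\lambda$.
\end{prop}

\begin{proof}
Suppose that $\frac12(n_a\cdot q)^2$ and $\frac12(n_b\cdot q)^2$ lie in two given
arcs of length at most $C\delta$, where $\delta\geq\sigma$. Then $n_a\cdot q$ and
$n_b\cdot q$ each lie in $C\lambda^4$ intervals of length $C\delta^{1/2}$. Since
$(n_a,n_b)$ is a basis of $Y$, $\theta$ lies in a set of measure
$C\lambda^{10}\delta^{1/2}$.

Put $\delta_1=\lambda^{-22}$ and $\delta_2=\lambda^{-22}\delta_1^{2D}$. By the
choice of $M$ we have $\sigma=\lambda^{-22}(\delta_1\delta_2)^{2D}$. Our two
numbers are within $3\sigma$ of points $\theta_a\in B^a_\lambda$ and
$\theta_b\in B^b_\lambda$. Up to symmetry there are three cases:
$|\theta_a|_\T,|\theta_b|_\T<\delta_1$; or $|\theta_a|_\T\geq\delta_1$ and
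$|\theta_b|_\T<\delta_2$; or $|\theta_a|_\T\geq\delta_1$ and
$|\theta_b|_\T\geq\delta_2$. By Proposition \ref{p2},
\[|\mathcal E_\lambda|\leq C\lambda^{10}\big(\delta_1^{1/2}
+\delta_1^{-D}\delta_2^{1/2}+(\delta_1\delta_2)^{-D}\sigma^{1/2}\big)
=3C\lambda^{-1}.\]
This is summable over dyadic $\lambda$.
\end{proof}

\section{A localized Fourier--Bloch--Gelfand transform}

We now observe the solution in phase space at a sparse sequence of times, and we
determine which transitions can occur between two observations.

\subsection{Notation and definitions}
Put $\eps=1/(10M)$. Fix $L\geq100$ with $(L-10)\mu\geq L+2$, and then fix $s$ so
that $(2s-1)L\leq\frac18$. All indices $j,k,l$ below are large. Let
\[t_k\in J_k=[k^L,(k+\tfrac12)^L],\quad\Delta_k=t_{k+1}-t_k,\quad
r_k=k^{L-10},\quad\ell_k=k^{L-3/4}.\]
Then $k^{L-1}\leq\Delta_{k-1},\Delta_k<2Lk^{L-1}$. The times $t_k$ will be chosen
in Lemma \ref{l9}, and no constant depends on this choice.

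Let $Z=\T\times X\times X$, with points $z=(\theta,x,p)$, and let
\[Z_k=\{z\in Z:\ |x|\leq k^{L+\eps},\ |p|\leq k^\eps\}.\]
Define $Z_k^\flat$ in the same way with $\eps/5$ in place of $\eps$. Let
$g_{x,p}(y)=C_ke^{ip\cdot y-|y-x|^2/k^L}$, normalized so that
$\varphi\mapsto\la g_{x,p},\varphi\ra$ is an isometry into $L^2(X\times X)$. For
$|\tau|\leq k^L$, the packet $U_0(\tau)g_{x,p}$ is concentrated within $k^{L/2+1}$
of $x+\tau p$ in position, and within $k^{1-L/2}$ of $p$ in momentum.

Fix a nonzero real function $c\in\mathcal C_0^\infty(-1,1)$. Let $c_k(n)$ be the
multiple of $c(n/k^{21})$ with $\sum_nc_k(n)^2=1$. The function
$\gamma_k(\theta)=\sum_nc_k(n)e^{2\pi in\theta}$ is negligible for
$|\theta|_\T\geq k^{-20}/2$. Define
\begin{equation}\label{W}
\begin{split}
W_k\psi(\theta,x,p)&=\sum_{n\in\Z}c_k(n)e^{2\pi in\theta}
\la g_{x,p},U(t_k+2\pi n)\psi\ra\\
&=\la g_{x,p},U(t_k)\gamma_k(\theta-\Theta)\psi\ra .
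\end{split}
\end{equation}
By Parseval's identity, $W_k:L^2(X)\to L^2(Z)$ is an isometry. We define $W_k^a$
and $W_k^0$ likewise from $U_a$ and $U_0$, whose quasi-energies are
$\Theta^a+\frac12p_a^2$ and $\frac12p^2$. Every statement about $U$ and $W_k$ in
this section applies to $U_a$ and $W_k^a$ as a special case.

The volume of $Z_k$ is polynomial in $k$, so negligible pointwise bounds on $Z_k$
give negligible operator bounds. For instance, the second line of \eqref{W} shows
that, if $\lambda\leq k^\eps$ and $A\subset Z_k$,
\begin{equation}\label{off}
\one_AW_k^a(1-E^a_\lambda)\ \text{ is negligible when }\
\theta-\tfrac12p_a^2\notin\tilde B^a_\lambda\ \text{ on }A.
\end{equation}
Here we used $\sigma\geq k^{-1/10}$.

Let $\mathcal D$ be the set of unit vectors $f(\Theta)\varphi$, where $\varphi$ is
a Schwartz function and $f\in\mathcal C_0^\infty(\T\setminus\Sigma)$. By Theorem
\ref{tMS} and \eqref{kato}, the span of $\mathcal D$ is dense in
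$\mathcal H_{pp}^\perp$, and each $\psi\in\mathcal D$ has an absolutely continuous
spectral measure and satisfies
\begin{equation}\label{ld3}
\int_\R\|\la x\ra^{-s}U(t)\psi\|^2dt<\infty .
\end{equation}

\begin{lem}\label{l2}
If $\psi\in\mathcal D$, then $\one_{Z\setminus Z_k^\flat}W_k\psi$ is negligible.
The operator $\one_{Z\setminus Z_k}W_kW_j^*\one_{Z_j^\flat}$ is negligible,
uniformly in $j\leq k$.
\end{lem}

\begin{proof}
Up to a negligible error, $f(\Theta)\varphi$ is a combination with bounded
coefficients of the vectors $U(2\pi n)\varphi$, $|n|\leq k$. Apply Lemma \ref{l1}
to $\varphi$ with $T=2k^L$ and $\kappa=\eps/20$. For the second assertion, apply it
with $\kappa=\eps/4$ to the packets of index $j$ centered in $Z_j^\flat$.
\end{proof}

\subsection{Admissible steps}

\begin{defi}
A pair $(z,z')\in Z_k\times Z_{k+1}$ is an admissible step if
$|\theta'-\theta|_\T\leq k^{-20}$, $|x'-x|\leq\ell_k$, and one of the following
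holds.
\begin{enumerate}
\item[(C)] $|x|\leq k^{L-1/2}$.
\item[(F)] $|p'-p|\leq k^{-20}$ and $|x'-x-\Delta_kp|\leq k^{L-20}$.
\item[(I)] For some pair $a$, the inequalities {\rm(F)} hold for the components
$x_a,p_a$, and there are times $t_k\leq\tau_1\leq\tau_2\leq t_{k+1}$ with
\[|x^a+(\tau_1-t_k)p^a|\leq r_k/10,\qquad
|x'^a-(t_{k+1}-\tau_2)p'^a|\leq r_k/10 .\]
\end{enumerate}
The admissible steps form a compact set $R_k$. A path is a sequence
$z(k)=(\theta(k),x(k),p(k))$ with $(z(k),z(k+1))\in R_k$.
\end{defi}

\begin{lem}\label{l3}
Let $A\subset Z_k$ and $A'\subset Z_{k+1}$ be Borel sets.

1) If $|x^b|\geq2\ell_k$ on $A$ for both $b\neq a$, and $|t-t_k|\leq2Lk^{L-1}$,
then
\[\|\one_A(W_kU(t)^*-W_k^aU_a(t)^*)\|\leq Ck^{-3}.\]

2) If $|x^b|\geq r_k$ on $A$ for all $b$, then
\[\|\one_A(W_kU(t_k)^*-W_k^0U_0(t_k)^*)\|\leq Ck^{-3}.\]

3) If $A\times A'$ does not meet $R_k$, then
$\|\one_{A'}W_{k+1}W_k^*\one_A\|\leq Ck^{-3}$.
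\end{lem}

\begin{proof}
Multiply each $V_b$ by $\chi(x^b/r_k)$, where
$\chi\in\mathcal C_0^\infty(|y|<1/20)$ equals $1$ near $0$. Over times
$O(k^{L-1})$ this changes the propagators by $O(k^{L-1}r_k^{-\mu})=O(k^{-3})$ in
norm. By Parseval's identity, it changes all the operators in the statement by
$O(k^{-3})$. The new potentials satisfy \eqref{hyp} uniformly in $k$. It suffices
to prove negligible pointwise bounds for them.

By Lemma \ref{l1} with $\kappa=2\eps$, a packet $g_{x,p}$ with $|p|\leq k^\eps$
stays concentrated within $\ell_k/2$ of $x$ over times $O(k^{L-1})$. By Duhamel's
formula we may drop every potential whose support does not meet this ball. This
proves 1). In the same way, the packet evolves freely as long as the line
$x+\tau p$ stays at distance at least $r_k/15$ from all $X_b$. During the time
shifts $2\pi n$ the line moves only by $O(k^{22})=o(r_k)$. This proves 2).

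For 3), consider the kernel of $W_{k+1}W_k^*$ at $(z',z)$. By the second line of
\eqref{W}, it is negligible unless $|\theta'-\theta|_\T\leq k^{-20}$. By the first
line, it is a combination of the numbers
\[\la g_{x',p'},U(t_{k+1}+2\pi n',t_k+2\pi n)g_{x,p}\ra .\]
These are negligible unless $|x'-x|\leq\ell_k$. If (C) fails, the ball above meets
the support of at most one potential, so $U$ may be replaced by some $U_a$. The
variable $x_a$ then moves freely, and the kernel is negligible unless (F) holds for
$x_a,p_a$. Suppose that the times $\tau_1\leq\tau_2$ in (I) do not exist. Then
either one of the two lines misses the tube $|y^a|\leq r_k/10$ during
$[t_k,t_{k+1}]$, or the line through $z'$ leaves the tube before the line through
$z$ enters it. In both cases the two packets can be brought to a common time by the
free evolution. The kernel is then negligible unless (F) holds.
\end{proof}

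\begin{lem}\label{l4}
Let $k<l$, and let $A\subset Z_k^\flat$ and $A'\subset Z_l$ be compact.

1) If no path joins $A$ to $A'$, then $\|\one_{A'}W_lW_k^*\one_A\|\leq C/k$.

2) If every path from $A$ to $A'$ satisfies $|x^b(j)|\geq2\ell_j$ for $b\neq a$ and
$k\leq j\leq l$, then $\|\one_{A'}(W_lW_k^*-W_l^aW_k^{a*})\one_A\|\leq C/k$.
\end{lem}

\begin{proof}
Write $W_lW_k^*=T_{l-1}\cdots T_k$ with $T_j=W_{j+1}W_j^*$. By Lemma \ref{l2} we
may insert $\one_{Z_j}$ between the factors. Working from the right, we replace
$Z_j$ by the compact set of points that can be reached from $A$. Then, working from
the left, we replace this set by the set $A_j$ of points lying on paths from $A$ to
$A'$. By Lemma \ref{l3}, 3), each replacement costs $O(j^{-3})$. So our operator
equals the product of the factors $\one_{A_{j+1}}T_j\one_{A_j}$ up to $O(1/k)$,
which proves 1). The same holds for $W^a$, with the same sets. Under the hypothesis
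of 2), corresponding factors differ by $O(j^{-3})$, by Lemma \ref{l3}, 1).
\end{proof}

\section{Geometry of paths}

This section is purely classical. Fix $\alpha>0$ such that nonzero vectors of $X_a$
and $X_b$, $a\neq b$, make an angle at least $4\alpha$. Let
$\rho(x,p)=x\cdot p/|x|$ be the radial velocity. It increases along straight lines.

A step satisfying (C) is \emph{central}. Any other step is called \emph{free} if it
satisfies (F), and an \emph{$a$-collision} otherwise; the pair $a$ in (I) is then
unique. The \emph{points} of a path are the triples $(t_k,x(k),p(k))$, together
with the entry and exit points of its collisions,
\[(\tau_1,\ x+(\tau_1-t_k)p,\ p),\qquad(\tau_2,\ x'-(t_{k+1}-\tau_2)p',\ p').\]
These two points have the indices $k$ and $k+1$. A path is \emph{$c$-outgoing} if
$\rho\geq c$ and $|y|\geq c\tau$ at each of its points $(\tau,y,p)$.

\begin{lem}\label{l5}
In a non-central step, $\rho$ decreases by at most $k^{-9}$ from each point to the
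next, and
\begin{equation}\label{rad}
\rho(k)-Ck^{-9}\leq\frac{|x(k+1)|-|x(k)|}{\Delta_k}\leq\rho(k+1)+Ck^{-9}.
\end{equation}
Suppose that $\rho\geq c$ and $|y|\geq c\tau$ at a point of index $k$, where
$c\geq k^{-1/3}$. Then the rest of the path is $(c-Ck^{-8})$-outgoing and has no
central step. If the path is infinite, $\rho(l)$ and $|x(l)|/t_l$ tend to a common
limit $v\in(0,\infty]$.
\end{lem}

\begin{proof}
Up to errors $O(r_k)$ in position and $k^{-20}$ in momentum, a free step is a
straight segment. Up to the same errors, a collision consists of three segments,
the middle one lying in $X_a$ and having velocity $p_a$. At its entry and exit
points we have $\rho(y,p)=\rho(y_a,p_a)+O(r_kk^\eps/|y|)$, with
$|y|\geq k^{L-1/2}/2$. This gives the first assertion. On each segment the
derivative of $|y|$ is $\rho$, and $r_k/\Delta_k\leq k^{-9}$, which gives
\eqref{rad}. The remaining assertions follow by induction and summation.
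\end{proof}

A \emph{flight} is a maximal run of indices joined by free steps, together with the
exit point before it and the entry point after it, when these exist. If
$(\tau,y,p)$ and $(\tau',y',p')$ are points of one flight, with $\tau\leq\tau'$ and
indices $j\leq l$, summation of (F) gives
\begin{equation}\label{fl}
\begin{gathered}
p'=p+O(j^{-19}),\qquad y'-y=(\tau'-\tau)\big(p+O(j^{-19})\big),\\
y'-y=(\tau'-\tau)p'+O(l^{L-19}).
\end{gathered}
\end{equation}
A flight leading from an $a$-collision to a $b$-collision with $b\neq a$ is a
\emph{transfer} from $a$ to $b$. We also use the angular momentum
$x\wedge p=x_a\wedge p_a+x^a\wedge p^a\in\Lambda^2\R^d$, which does not depend
on $a$.

\begin{lem}\label{l6}
Fix $c>0$ and consider a $c$-outgoing path. Below, $o(1)$ tends to $0$ as its first
index tends to infinity.

1) Let $(\tau,y,p)$ precede $(\tau',y',p')$ on a flight, and let the angle between
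$y$ and $y'$ be at least $\alpha$. Then
\[\rho(y',p')\geq\frac{\rho(y,p)}{\cos\alpha}-o(1),\qquad
\frac{|y'|}{\tau'}\geq\frac c{\cos\alpha}-o(1).\]
This applies in particular to the two ends of a transfer.

2) If a flight leads from an $a$-collision to an $a$-collision, then
$|x^a(k)|<r_k$ at all its indices.

3) Let a transfer from $a$ to $b$ start at the point $(\tau,y,p)$ of index $j$.
Then $|p^a|\geq c_1|p|$ and $|p_b|\geq c_1|p|$, with $c_1=c_1(\alpha)>0$. The index
$j+1$ belongs to the transfer, and $x(j+1)$ is at distance more than $r_{j+1}$ from
the three subspaces $X_{a'}$. If moreover $|y\wedge p|\leq Cj^{L-9+\eps}$, then
\begin{equation}\label{col}
p=q\otimes\omega+O(j^{-8})\quad\text{for some }q\in Y,\ \omega\in\R^d,\ |\omega|=1 .
\end{equation}
\end{lem}

\begin{proof}
1) Let $\phi$ be the angle and $T=\tau'-\tau$. Let $\bar\rho,\bar\rho'$ be the
radial components at $y,y'$ of $\bar p=(y'-y)/T=p+O(j^{-19})$. Then
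\[T\bar\rho=|y'|\cos\phi-|y|,\qquad T\bar\rho'=|y'|-|y|\cos\phi .\]
Since $\bar\rho\geq c-o(1)>0$, we have $\cos\phi>0$ and $|y|<|y'|$. It follows that
$\bar\rho\leq\bar\rho'\cos\phi$ and $|y'|\cos\phi\geq(c-o(1))\tau'$. For later use
we also note that
\begin{equation}\label{cmp}
(1-\cos\alpha)|y'|\leq T\bar\rho'\leq T|\bar p|\leq2|y'| .
\end{equation}

2) Suppose that $|x^a(k)|\geq r_k$, and put $\omega=x^a(k)/|x^a(k)|$. Apply the
last formula of \eqref{fl} between the initial point and the index $k$. It gives
$\omega\cdot p^a(k)\geq\frac45r_k/t_k$. At the final point $(\tau',y',p')$, of
index $l\geq k$, we obtain
\[\omega\cdot y'^a\geq r_k+(\tau'-t_k)\big(\tfrac45r_k/t_k-Ck^{-19}\big)
\geq\tau'r_k/(2t_k)>r_l/10 .\]
This contradicts (I).

3) Let $(\tau',y',p')$ be the final point. We have $|y^a|+|y'^b|\leq Cj^{-10}|y'|$.
Hence $T|\bar p^a|\geq|y'|\sin\alpha$ and $|p_b|\geq\bar\rho'-o(1)$. Together with
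\eqref{cmp} and $|p|\geq c$, this proves the two lower bounds. A step has length at
most $\ell_j=o(|y|)$, so $j+1$ belongs to the transfer, and
$r_{j+1}<|x^a(j+1)|\leq3\ell_j$. This proves the second assertion.

By \eqref{cmp}, $|y'|/T\leq Cj^\eps$. Thus
\[p=e_b\otimes\xi-e_a\otimes\zeta+O(j^{-9}),\qquad\xi=y'_b/T,\quad\zeta=y_a/T .\]
Put $\omega=y_a/|y_a|$. The bound on $y\wedge p$ gives
$\omega\wedge p_a=O(j^{-8})$. Since $p_a=(e_a\cdot e_b)\xi-\zeta+O(j^{-9})$ and
$e_a\cdot e_b\neq0$, we get $\omega\wedge\xi=O(j^{-8})$. This proves \eqref{col}.
\end{proof}

The following relatively open subset of $Z_k$ describes a pair which is passing by:
\[P^a_{k,\lambda}=\{z\in Z_k:\ \rho>1,\ |x|>t_k,\
r_k<|x^a|<4Lk^{L-1}|p^a|,\ |p_a|<\lambda^2\}.\]
On this set $|x^a|<\ell_k$, and $|x^b|\geq2\ell_k$ for $b\neq a$.

\begin{lem}\label{l7}
A path satisfies $z(k)\in P^a_{k,\lambda}$ for at most $C\log\lambda$ indices $k$.
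\end{lem}

\begin{proof}
After its first visit the path is $\frac12$-outgoing, and at every visit
$\rho\leq\lambda^2+1$. By Lemma \ref{l5} and Lemma \ref{l6}, 1), there are at most
$C\log\lambda$ transfers between the first visit and any other. By Lemma \ref{l6},
2), the flights containing a visit are transfers, except possibly the first and the
last. If $k<l$ are visits on one flight, then $|p^a(k)|>k^{-9}/4L$, and \eqref{fl}
gives
\[\tfrac12(t_l-t_k)|p^a(k)|\leq|x^a(k)|+|x^a(l)|\leq12Ll^{L-1}|p^a(k)| .\]
Hence $l-k\leq C$.
\end{proof}

\section{Finiteness of the asymptotic speed}

Fix $\psi\in\mathcal D$, and let $\nu_k=|W_k\psi|^2dz$, a probability measure on
$Z$. This section is devoted to the following result.

\begin{Thm}\label{t4}
For a suitable choice of the times $t_k$, there is a random sequence $z(k)$ such
that $z(k)$ has law $\nu_k$ and, almost surely, $\rho(k)$ and $|x(k)|/t_k$ tend to
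a common limit $v$ with $0<v<\infty$.
\end{Thm}

\subsection{Couplings}
We use Strassen's theorem \cite[Theorem 11]{St}. Let $\nu,\nu'$ be probability
measures on Polish spaces, and let $R$ be a closed subset of the product. Suppose
that $\nu'(O)\leq\nu(R^{-1}O)+\eta$ for every open set $O$. Then some probability
measure with marginals $\nu,\nu'$ gives $R$ mass at least $1-\eta$.

\begin{lem}\label{l8}
Let $R\subset Z_k\times Z_{k+1}$ be closed. Suppose that
\begin{equation}\label{eta}
|\la W_{k+1}^*\one_{A'}W_{k+1}\psi,W_k^*\one_AW_k\psi\ra|\leq\eta
\end{equation}
whenever $A\times A'\subset(Z_k\times Z_{k+1})\setminus R$. Then $\nu_k$ and
$\nu_{k+1}$ have a coupling for which the complement of $R$ has mass at most
$2\eta$ plus a negligible quantity.
\end{lem}

\begin{proof}
Put $Q=W_k^*\one_AW_k$ and $Q'=W_{k+1}^*\one_{A'}W_{k+1}$. Both lie between $0$ and
$1$, so
\[\nu_{k+1}(A')=\la Q'\psi,Q\psi\ra+\la Q'\psi,(1-Q)\psi\ra
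\leq\eta+\big(\nu_{k+1}(A')(1-\nu_k(A))\big)^{1/2}.\]
Hence $\nu_{k+1}(A')\leq1-\nu_k(A)+2\eta$. Take $A'=O\cap Z_{k+1}$ and
$A=Z_k\setminus R^{-1}O$, and apply Lemma \ref{l2} and Strassen's theorem.
\end{proof}

Successive couplings define a Markov chain with marginals $\nu_k$. We first apply
this with $R=R_k$ and $\eta=Ck^{-3}$, as Lemma \ref{l3} allows. The expected number
of inadmissible steps of the chain is finite, and Lemma \ref{l7} applies between
such steps. Taking expectations, we obtain
\begin{equation}\label{count}
\sum_k\nu_k(P^a_{k,\lambda})\leq C\log\lambda .
\end{equation}

Next we forbid fast exits outside the windows. Put
\[I^a_{k,\lambda}=\{z\in P^a_{k,\lambda}:\
\theta-\tfrac12p_a^2\notin\tilde B^a_\lambda\},\qquad
F^a_{k,\lambda}=I^a_{k,\lambda}\cap\{|p^a|>\lambda\}.\]
Let $R_k'$ be obtained from $R_k$ by removing the steps which do not satisfy (F)
and lie in $I^a_{k,\lambda}\times F^a_{k+1,\lambda}$ for some $a$ and some
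$\lambda\leq k^\eps$. The set $R_k'$ is closed.

\begin{prop}\label{p5}
There is a random sequence $z(k)$ with marginals $\nu_k$ such that, almost surely,
$(z(k),z(k+1))\in R_k'$ for all large $k$.
\end{prop}

\begin{proof}
Let $A\times A'\subset(Z_k\times Z_{k+1})\setminus R_k'$. Assume first that
$A\subset I^a_{k,\lambda}$ and $A'\subset F^a_{k+1,\lambda}$, with
$\lambda\leq k^\eps$. We claim that
\begin{equation}\label{block}
\|\one_{A'}W_{k+1}W_k^*\one_A\|\leq C\lambda^{-1}.
\end{equation}
Put $S=U_a(t_k)W_k^{a*}\one_A$ and $S'=U_a(t_{k+1})W_{k+1}^{a*}\one_{A'}$, and let
$S_0,S_0'$ be their free analogues. Up to errors $O(k^{-3})$ we have the following
facts. By Lemma \ref{l3}, the operator in \eqref{block} equals
$S'^*U_a(t_{k+1},t_k)S$, and $S=S_0$, $S'=S_0'$. By \eqref{off}, $S$ takes its
values in $\Ran U_a(t_k)E^a_\lambda$. Finally, $S_0'=\one(|p^a|\geq\lambda/2)S_0'$.
By Proposition \ref{p3}, our operator therefore equals
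\[S_0'^*U_0(\Delta_k)S_0+O(\lambda^{-1})
=\one_{A'}W^0_{k+1}W_k^{0*}\one_A+O(\lambda^{-1}).\]
The first term is negligible, since $A\times A'$ contains no admissible step
satisfying (F). This proves \eqref{block}.

In general, sort the points of $A'$ according to the pair $a$ and the largest
$\lambda\leq k^\eps$ for which they belong to $F^a_{k+1,\lambda}$. This gives
$O(\log k)$ sets $A'_{a,\lambda}$ and a remainder $A_0'$. The sets
$I^a_{k,\lambda}$ increase with $\lambda$. Therefore $A\times A_0'$ and
$(A\setminus I^a_{k,\lambda})\times A'_{a,\lambda}$ do not meet $R_k$. By Lemma
\ref{l3} and \eqref{block}, the bound \eqref{eta} holds with
\[\eta_k=Ck^{-2}+C\sum_{a,\lambda}\lambda^{-1}
\big(\nu_k(P^a_{k,\lambda})+\nu_{k+1}(P^a_{k+1,\lambda})\big).\]
By \eqref{count}, $\sum_k\eta_k<\infty$. We conclude by Lemma \ref{l8} and the
Borel--Cantelli lemma.
\end{proof}

\subsection{Choice of the times}
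Consider the following conditions on a point $z\in Z_k$.
\begin{enumerate}
\item[(S1)] If $|x^a|\geq r_k$ for all $a$, then
$|\theta-\frac12p^2|_\T\leq k^{-20}$.
\item[(S2)] If $|x|\geq t_k$ and $|x^a|\leq r_k$, then
$\theta-\frac12p_a^2\in\tilde B^a_\lambda$ for all $\lambda\leq k^\eps$.
\end{enumerate}

\begin{lem}\label{l9}
The times $t_k\in J_k$ can be chosen so that {\rm(S1)} and {\rm(S2)} hold outside a
set of $\nu_k$-measure $O(k^{-6})$, and $\liminf_k\nu_k(|x|\leq k^{L-1/4})=0$.
\end{lem}

\begin{proof}
For (S1) this follows from Lemma \ref{l3}, 2) and \eqref{W}, for any $t_k$. Let
$\lambda$ be the largest dyadic number not exceeding $k^\eps$, and let $A$ be the
set where (S2) fails for the pair $a$. By Lemma \ref{l3}, 1) with $t=k^L$, and by
\eqref{off},
\[\one_AW_k\psi=\one_AW_k^a\varphi+O(k^{-3}),\qquad
\varphi=E^a_\lambda U_a(k^L)^*U(k^L)\psi .\]
The vector $\varphi$ does not depend on $t_k$. By Parseval's identity,
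\[\|\one(|x^a|\leq r_k)W_k^a\varphi\|^2
\leq Cr_k^{2s}\sum_nc_k(n)^2\|w_aU_a(t_k+2\pi n)\varphi\|^2 .\]
By \eqref{ld}, the mean of the right side over $t_k\in J_k$ is at most
$Cr_k^{2s}k^{1-L}\lambda^{3M}\leq Ck^{-8}$. In the same way, the mean of
$\nu_k(|x|\leq k^{L-1/4})$ is at most $Ck^{7/8}b_k$, where
\[b_k=\int_{(k-1)^L}^{(k+1)^L}\|\la x\ra^{-s}U(t)\psi\|^2dt .\]
By \eqref{ld3} we have $\liminf kb_k=0$. It remains to choose $t_k$ so that each of
these four quantities is at most five times its mean.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
Take the times of Lemma \ref{l9} and the sequence of Proposition \ref{p5}. Almost
surely, from some index on, its steps belong to $R_k'$ and its terms satisfy (S1)
and (S2). Almost surely, $|x(k)|>k^{L-1/4}$ for infinitely many $k$. Moreover
$\theta(k)=\theta_\infty+O(k^{-19})$ for some $\theta_\infty$. By \eqref{W}, the
law of $\theta(k)$ is the convolution of $|\gamma_k|^2$ with the spectral measure
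of $\psi$. So the law of $\theta_\infty$ is this spectral measure, which is
absolutely continuous. By Proposition \ref{p4}, almost surely $\theta_\infty$
belongs to only finitely many $\mathcal E_\lambda$. We fix a sequence with all
these properties.

\emph{The limit exists and is positive.} Take a large $k$ with $|x(k)|>k^{L-1/4}$,
and let $j<k$ be the last index with $|x(j)|\leq k^{L-1/2}$. By the definition of
the sets $Z_i$ we have $j\geq k^{1/2}$. The steps between $j+1$ and $k$ are not
central, and $|x(j+1)|\leq2k^{L-1/2}$. By Lemma \ref{l5},
\[\tfrac12k^{L-1/4}\leq(t_k-t_{j+1})\big(\rho(k)+Ck^{-4}\big).\]
Hence $\rho(k)\geq k^{-1/3}$, and Lemma \ref{l5} gives the limit $v\in(0,\infty]$.

\emph{The limit is finite.} Suppose that $v=\infty$. If there were only finitely
many collisions, $p(k)$ would converge. If all late collisions involved the same
pair $a$, then $p_a(k)$ would converge, while $\rho\leq|p_a|+o(1)$ at their exit
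points. So there are infinitely many transfers. Each non-central step changes
$x\wedge p$ by $O(r_kk^\eps)$. Hence $x(k)\wedge p(k)=O(k^{L-9+\eps})$, and
\eqref{col} holds for all late transfers.

Consider a late transfer from $a$ to $b$, with first index $j$ and initial momentum
$p$. The next transfer starts with the exit from a $b$-collision. Let $\tilde p$ be
its initial momentum. Only $b$-collisions occur in between, so
$\tilde p_b=p_b+O(j^{-19})$. Choose $\lambda$ with
$|p|^{2/3}\leq\lambda<2|p|^{2/3}$. Since $|p|\leq j^\eps$ and $|p|$ is large, Lemma
\ref{l6}, 3) gives
\[\lambda\leq(j-1)^\eps,\qquad|p|\leq\lambda^2/2,\qquad
|p^a|>\lambda,\qquad|\tilde p^b|>\lambda .\]

We claim that $\theta-\frac12p_a^2\in\tilde B^a_\lambda$ at one of the two ends of
the $a$-collision $(z(j-1),z(j))$. If $|x^a(i)|\leq r_i$ for $i=j-1$ or $i=j$, this
is (S2). Otherwise (I) shows that $z(i)\in P^a_{i,\lambda}$ for both values of $i$,
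and the claim follows from the definition of $R_{j-1}'$. The same argument applies
to the $b$-collision which precedes the next transfer. Thus
$\theta_\infty-\frac12p_a^2$ and $\theta_\infty-\frac12p_b^2$ are within
$O(j^{-18})$ of $\tilde B^a_\lambda$ and $\tilde B^b_\lambda$, respectively.

By (S1) at the index $j+1$ we have $\theta_\infty=\frac12p^2+O(j^{-18})$ modulo
$1$. Inserting \eqref{col}, we see that, up to errors $O(j^{-7})$,
\[\theta_\infty=\tfrac12|q|^2,\qquad\tfrac12(n_a\cdot q)^2\in\tilde B^a_\lambda,
\qquad\tfrac12(n_b\cdot q)^2\in\tilde B^b_\lambda .\]
As $\sigma\geq j^{-1/10}$, this means that $\theta_\infty\in\mathcal E_\lambda$.
But $\lambda\to\infty$ along the sequence of transfers, which is a contradiction.
\qed

\section{Proof of Theorems \ref{t1} and \ref{t2}}

By time reversal it suffices to treat $t\to+\infty$. A transfer increases the speed
by a fixed factor, so only one pair can act on a state whose speed stays in a
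narrow band. The next lemma makes this precise. Put
$\Gamma_k^c=\{z:\rho\geq c,\ |x|\geq ct_k\}$. Let $\mathcal K_a$ be the set of $z$
for which $x$ makes an angle at least $2\alpha$ with both $X_b$, $b\neq a$. The
three sets $\mathcal K_a$ cover $\{x\neq0\}$.

\begin{lem}\label{l10}
Let $0<c<c''<c/\cos\alpha$. For large $k$, for $l>k$, and for Borel sets
$A\subset Z_k^\flat\cap\Gamma_k^c\cap\mathcal K_a$ and
$A'\subset\{|x|\leq c''t_l\}$,
\[\|\one_{A'}(W_lW_k^*-W_l^aW_k^{a*})\one_A\|\leq C/k .\]
\end{lem}

\begin{proof}
By Lemma \ref{l2} we may assume that $A'\subset Z_l$, and we may replace both sets
by their closures. A path starting in $A$ is $(c-o(1))$-outgoing. Suppose that
$x(j)$ makes an angle less than $\alpha$ with some $X_b$, $b\neq a$, and take the
first such $j\leq l$. Only $a$-collisions occur before $j$. So the flight
containing $j$ starts in $A$ or at the exit from an $a$-collision, and in both
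cases in $\mathcal K_a$. By Lemma \ref{l6}, 1) and Lemma \ref{l5}, we have
$|x(l)|/t_l\geq c/\cos\alpha-o(1)>c''$, and the path does not end in $A'$. Hence
Lemma \ref{l4}, 2) applies.
\end{proof}

\noindent\textit{Proof of Theorem \ref{t1}.} \emph{Existence.} For $\Omega_0^+$
this is Cook's argument, applied to states whose momenta avoid the $X_a$. For
$\Omega_a^+$ it suffices to consider $\varphi=\varphi_1\otimes\varphi_2$, where
$\varphi_1$ is an eigenvector of $U^a(2\pi)$ and
$\hat\varphi_2\in\mathcal C_0^\infty(c<|p_a|<c'')$, with $c,c''$ as in Lemma
\ref{l10}. Take any times $t_k\in J_k$, and put
\[A_k=Z_k^\flat\cap\Gamma_k^c\cap\mathcal K_a\cap\{|x|\leq c''t_k\},\qquad
\psi_k=W_k^*\one_{A_k}W_k^a\varphi .\]
The orbit $U^a(t)\varphi_1$ is relatively compact, so
$\one_{Z\setminus A_k}W_k^a\varphi\to0$. By Lemma \ref{l3}, 1), we have
$U(t)^*U_a(t)\varphi=\psi_k+o(1)$ for $t_k\leq t\leq t_{k+1}$. By Lemma \ref{l10},
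$\la\psi_l,\psi_k\ra\to\|\varphi\|^2$ as $k\to\infty$, uniformly in $l>k$. Since
$\|\psi_k\|\leq\|\varphi\|$, the sequence $\psi_k$ converges.

The subspaces in the theorem are closed. They are mutually orthogonal, because the
limiting distributions of $x/t$ are carried by the disjoint sets $\{0\}$,
$X\setminus\bigcup X_a$ and $X_a\setminus\{0\}$. Let $\mathcal R$ be the sum of the
ranges. By two-body completeness, $\tilde\Omega_a=\slim U(t)^*U_a(t)$ exists on all
of $L^2(X)$, and its range lies in $\mathcal R$.

\emph{Decomposition according to the speed.} It remains to show that each
$\psi\in\mathcal D$ belongs to $\mathcal R$. Take $t_k$ and $v$ from Theorem
\ref{t4}. Let $c>0$ not be an atom of $v$, and put
$Q_k^c=W_k^*\one_{\Gamma_k^c\cap Z_k^\flat}W_k$. Then
\[\|Q_k^c\psi\|^2\leq\la\psi,Q_k^c\psi\ra\longrightarrow\mathbb P(v>c).\]
Let $0<c_-<c$. By Lemmas \ref{l2}, \ref{l4} and \ref{l5}, the vector
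$W_lQ_k^c\psi$ is supported in $\Gamma_l^{c_-}$ up to an error $O(1/k)$, for all
$l>k$. Hence, uniformly in $l>k$,
\[|\la Q_l^c\psi,Q_k^c\psi\ra-\la\psi,Q_k^c\psi\ra|
\leq\mathbb P(c_-\leq v\leq c)^{1/2}+o(1).\]
Letting $c_-\to c$, we see that $Q_k^c\psi$ converges to a vector $\psi^c$. We have
$\|\psi^c\|^2\leq\mathbb P(v>c)$ and $\|\psi-\psi^c\|^2\leq\mathbb P(v<c)$. Since
$0<v<\infty$, it follows that $\psi^c\to\psi$ as $c\to0$ and $\psi^c\to0$ as
$c\to\infty$. So it suffices to prove that $\varphi=\psi^c-\psi^{c'}$ belongs to
$\mathcal R$ when $c<c'<c/\cos\alpha$ are not atoms.

\emph{Comparison with the channels.} By Theorem \ref{t4},
\begin{equation}\label{band}
\varphi=\lim_kW_k^*\one_{A_k}W_k\psi,\qquad
A_k=Z_k^\flat\cap\Gamma_k^c\cap\{|x|\leq c't_k\}.
\end{equation}
Choose $c''\in(c',c/\cos\alpha)$ and a smooth function $f$, with $0\leq f\leq1$,
equal to $1$ near $[0,c']$ and to $0$ on $[c'',\infty)$. Put $f_l=f(|x|/t_l)$.
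Using \eqref{band} with $k=l-1$, together with Lemmas \ref{l2} and \ref{l3}, we get
$(1-f_l)W_l\varphi\to0$. Split $A_k$ into three sets $A_{k,a}\subset\mathcal K_a$,
and put $\varphi_{k,a}=W_k^{a*}\one_{A_{k,a}}W_k\psi$. By Lemma \ref{l10},
\begin{equation}\label{last}
\lim_{k\to\infty}\limsup_{l\to\infty}
\Big\|W_l\varphi-\sum_af_lW_l^a\varphi_{k,a}\Big\|=0 .
\end{equation}
By two-body completeness there is $\varphi'_{k,a}$ such that
\[f(|x|/t)U_a(t)\varphi_{k,a}-U_a(t)\varphi'_{k,a}\to0,\qquad t\to\infty.\]
Indeed, $f(|x|/t)$ acts asymptotically as $f(|p_a|)$ on the bound part and as
$f(|p|)$ on the asymptotically free part. The Gaussians in \eqref{W} have width
$o(t_l)$, so Parseval's identity gives
$f_lW_l^a\varphi_{k,a}-W_l\tilde\Omega_a\varphi'_{k,a}\to0$. Since $W_l$ is an
isometry, \eqref{last} becomes
\[\varphi=\lim_k\sum_a\tilde\Omega_a\varphi'_{k,a}.\]
Thus $\varphi\in\mathcal R$. \qed

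\medskip
\noindent\textit{Proof of Theorem \ref{t2}.} The vectors which have the stated
property for $t\geq0$ form a closed subspace. It contains the eigenvectors of
$U(2\pi)$, whose orbits are relatively compact. The evolutions $U_0(t)\varphi$ and
$U_a(t)\Pi^a\varphi$ have the same property, and bounded time intervals are covered
by continuity. So the subspace also contains $\mathcal R$, and Theorem \ref{t1}
completes the proof. \qed

\section{Examples of potentials}

Our first example is the AC Stark Hamiltonian
\[\tilde H(t)=\tfrac12p^2-\mathsf E(t)\cdot x+\sum_av_a(x^a).\]
Here the field $\mathsf E\in\mathcal C^\infty(\R;X)$ is $2\pi$-periodic with mean
zero, and the $v_a$ are real, with
$|\partial^\beta v_a(y)|\leq C_\beta\la y\ra^{-\mu-|\beta|}$ for some $\mu>1$. Let
$\xi(t)$ be a periodic solution of $\xi''=\mathsf E$. For a suitable real function
$\phi$, the usual change of frame
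$\mathcal T(t)=e^{i\phi(t)}e^{i\xi'(t)\cdot x}e^{-i\xi(t)\cdot p}$ shows that the
propagator of $\tilde H(t)$ is $\mathcal T(t)U(t)\mathcal T(0)^*$, where $U$
corresponds to
\[V_a(t,y)=v_a(y+\xi^a(t)).\]
These potentials satisfy \eqref{hyp}, and the same transformation applies to the
channel propagators. By Theorem \ref{t1}, this three-body AC Stark system is
asymptotically complete for every amplitude and every frequency of the field.

As a second example, take $V_a(y)=-\la y\ra^{-\mu}$ with $1<\mu<2$ for one pair,
and arbitrary potentials satisfying \eqref{hyp} for the other two. The pair $a$ has
infinitely many eigenvalues accumulating at $0$. Its cut-off resolvent is therefore
unbounded in every neighborhood of the threshold, and the analogue of the resolvent
hypothesis of \cite{Ki} fails. Theorems \ref{t1} and \ref{t2} still apply.

\end{document}
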